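\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\title{Higman's embedding theorem for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every recursively presented amenable group embeds in a
finitely presented amenable group, and that every countable amenable group
embeds in an amenable group of type $\FP_2$. Both statements also hold for
elementary amenable groups. In particular, there are elementary amenable
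groups of type $\FP_2$ which are not finitely presented.
\end{abstract}

\section{Introduction}

Higman's theorem \cite{Hig} says that a finitely generated group embeds in a
finitely presented group if and only if it is recursively presented. It is
natural to ask for which classes of groups the embedding can be made without
leaving the class. Baumslag \cite{Bau} and Remeslennikov \cite{Rem} showed
that this is possible for metabelian groups. The known proofs of Higman's
theorem create nonabelian free subgroups, and for amenable groups only
particular constructions have been available. Kharlampovich \cite{Kha}
simulated a Minsky machine in a finitely presented solvable group, and
Grigorchuk \cite{Gri} embedded his group of intermediate growth in a finitely
presented amenable group. An infinite finitely presented simple amenable
group was constructed recently in \cite{OAI}.

There is a parallel problem for the homological finiteness condition $\FP_2$.
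Bieri and Strebel \cite{BS} proved that metabelian groups of type $\FP_2$ are
finitely presented, while Bestvina and Brady \cite{BB} showed that this fails
for general groups. Leary \cite{Lea} then embedded every countable group in a
group of type $\FP_2$, and Bartholdi and Mikhailov \cite{BM} have extended his
theorem to type $\FP_n$. These constructions do not preserve amenability
either. To our knowledge, it has remained open whether an amenable group of
type $\FP_2$ must be finitely presented.

In this paper we prove that the theorems of Higman and Leary hold within the
class of amenable groups, and within the class of elementary amenable groups.
It follows that there are continuum many elementary amenable groups of type
$\FP_2$. Our groups contain infinite alternating groups, so the corresponding
problems for solvable groups are not settled here.

The idea is as follows. A register machine provides a $2$-complex, described
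by finitely many rules, whose fundamental group is the given group. We replace
its triangles by lattice polytopes whose sizes tend to infinity. Then a loop of
given length has trivial holonomy at all but finitely many base points, and
this makes the associated group of piecewise translations amenable. Finally we
show that a central extension of this group needs only finitely many
relations.

Several of our tools have earlier sources. Alternating groups of piecewise
defined maps were studied by Nekrashevych \cite{Nek}, and the closest
predecessor of our use of them to obtain amenable groups with finitely many
relations is \cite{OAI}. The way we propagate relations by commutators with
unused indices follows the treatment of Steinberg groups by Krsti\'c and
McCool \cite{KM}. Lemma \ref{lem:central} adapts the proof that $K_2$ is
central in \cite[Theorem 5.1]{Mil}. No theorem of these four works is needed
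in the proofs.

\section{Preliminaries and notations}

We put $\N=\{0,1,2,\dots\}$ and $[g,h]=ghg^{-1}h^{-1}$. A countable group is
\emph{recursively presented} if it has a presentation with a finite or
infinite list of generators and a recursively enumerable set of relators. An
\emph{elementary class} is a class of groups which contains all finite groups
and all abelian groups, and is closed under subgroups, quotients, extensions
and directed unions. Amenable groups form an elementary class. The smallest
one is the class of elementary amenable groups.

Let $J=\{1,2,3\}\times\N$. Houghton's group $H$ consists of the permutations of
$J$ which, outside a finite set, translate each of the three rays along itself.
It is elementary amenable and contains the finitary alternating group
$A=\Alt(J)$. The pointwise stabilizer of a finite subset of $J$ is isomorphic
to $H$. We use the following known results.

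\begin{thm}\label{thm:known}
$(1)$ {\rm\cite{Bro}} $H$ is finitely presented.\\
$(2)$ {\rm\cite[Theorem 1.1]{Cor}} A permutational wreath product of finitely
presented groups is finitely presented if the action has finitely generated
point stabilizers and finitely many orbits on pairs. Thus
$\Gamma^{(J)}\rtimes H$ is finitely presented whenever $\Gamma$ is.\\
$(3)$ {\rm\cite{BS}} The quotient of a finitely presented group by a perfect
normal subgroup is of type $\FP_2$ over $\Z$.\\
$(4)$ {\rm\cite{Min}} Let $T\subset\N^3$ be recursively enumerable. There is a
deterministic register machine, with increment and test-and-decrement
instructions, which halts on input $(i,j,l,0,\dots,0)$ if and only if
$(i,j,l)\in T$, and then has $i,j,l$ in its first three registers.
\end{thm}

\begin{lem}\label{lem:perf}
$(1)$ Let $\pi$ be a surjective homomorphism with central kernel, and $P$ a
perfect subgroup of its image. There is a unique perfect subgroup $M$ with
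$\pi(M)=P$. It lies in every subgroup whose image contains $P$.\\
$(2)$ Let $M$ be a perfect subgroup of a group. If the commutators $[g,m]$,
$m\in M$, lie in an abelian subgroup centralizing $M$, then $g$ centralizes $M$.
\end{lem}
\pf (1) If $\pi(V)=P$, then $\pi^{-1}(P)=V\ker\pi$. So $M=[V,V]$ does not
depend on $V$. Taking $V=M$ shows that $M$ is perfect. (2) The map
$m\mapsto[g,m]$ is a homomorphism to an abelian group. \eop

Consider a finite product of intervals of $\Z$. A \emph{half-space} is a
nonempty proper subset defined by one inequality $x_r\geq m$ or $x_r\leq m$.
A \emph{box set} is a member of the Boolean algebra generated by the
half-spaces. A \emph{piecewise translation} is a bijection which is a
translation on each member of a finite partition into box sets. The next lemma
is known; see \cite{BSa}.

\begin{lem}\label{lem:pt}
The piecewise translations form an elementary amenable group.
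\end{lem}
\pf An orthant of dimension $d$ is a product of $d$ half-lines and some
singletons. Every box set is a finite union of orthants. Call two
$d$-dimensional orthants equivalent if they contain a common one. Each class
has a representative on which a given piecewise translation is a translation.
Let $T_d$ be the subgroup of elements supported on finitely many orthants of
dimension at most $d$, so that $T_{-1}=1$. Recording the translation vectors
and the permutation of the classes gives a homomorphism from $T_d$ to the
restricted wreath product of a free abelian group with a finitary symmetric
group. Its kernel is $T_{d-1}$. \eop

The following form of the mitosis argument of Baumslag, Dyer and Heller
\cite{BDH} allows us to disregard central extensions.

\begin{lem}\label{lem:mit}
Let $G$ be a countable group in an elementary class $\mathcal{C}$. There is a
countable $Q\in\mathcal{C}$, generated by copies of $A_5$, such that $G$ embeds
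in every central extension of $Q$. If $G$ is recursively presented, so is $Q$.
\end{lem}
\pf For a group $K$, consider the compactly supported step functions
$\mathbf{R}\to K$ with dyadic break points. Let $S(K)$ be their semidirect
product with the group generated by $t\mapsto t+1$ and $t\mapsto 2t$. For
$g\in K$, let $g_1,g_2,g_3$ be the functions with value $g$ on $[0,1)$, $[1,2)$,
$[0,2)$ respectively. They are conjugate and $g_3=g_1g_2$. So $K$ embeds in the
commutator subgroup of $S(K)$.

Let $E(K)$ be the normal closure of $A_5$ in $S(K)^5\rtimes A_5$. It contains
\begin{equation}\label{eq:wr}
[(a,a^{-1},1,1,1),(b,1,b^{-1},1,1)]=([a,b],1,1,1,1),
\end{equation}
and hence a copy of $K$. Both constructions preserve $\mathcal{C}$ and
recursive presentability. Put $P=E(G)$ and $Q=E(S(P))$.

A central extension of $Q$ contains a central extension of $S(P)$. The maps
$g\mapsto g_i$ lift uniquely to homomorphisms $f_i$ defined on the universal
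central extension $\widetilde P$ of the perfect group $P$. The images of $f_1$
and $f_2$ commute by Lemma \ref{lem:perf}(2), so $f_3=f_1f_2$. If $z$ is in the
kernel of $\widetilde P\to P$, the elements $f_i(z)$ are central and conjugate,
hence equal. Thus $f_1(z)=1$, and $f_1$ induces an embedding of $P\supset G$.
\eop

\section{The embedding theorem}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $\mathcal{C}$ be an elementary class, for example the class of amenable
groups or that of elementary amenable groups. Let $G\in\mathcal{C}$ be
countable.\\
$(1)$ If $G$ is recursively presented, then $G$ embeds in a finitely presented
group in $\mathcal{C}$.\\
$(2)$ In any case, $G$ embeds in a group of type $\FP_2$ in $\mathcal{C}$.
\end{thm}

Both parts will follow from the next proposition, in which $Q$ need not be
amenable.

\begin{prop}\label{prop:main}
Let $Q$ be a recursively presented perfect group. There is a finitely
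presented group $U$ with normal subgroups $C\subset B$ such that $U/B$ is
elementary amenable, $C$ is central in $B$, and $B/C$ is a nonempty direct sum
of copies of $Q$. Each element of $U$ acts on $B/C$ by a permutation of the
summands followed by an inner automorphism in each summand.
\end{prop}

We fix such a group $Q$. Our first task is to describe it by finitely many
rules.

\begin{lem}\label{lem:complex}
There is a connected simplicial $2$-complex $K$ with $\pi_1(K)\cong Q$, which is
the union of its triangles, with the following properties.\\
$(1)$ The vertices have colours $1,2,3$, and each triangle has one vertex of
each colour.\\
$(2)$ The triangles are indexed by the pairs $(q,n)$ with $1\leq q\leq\kappa$
and $n\in E_q$, where $E_1,\dots,E_\kappa$ are box sets in some $\N^k$.\\
$(3)$ The set of colours of the common vertices of $(q,n)$ and $(q',n')$ depends
only on $(q,q',n'-n)$. It is empty for all but finitely many such triples, and
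it is empty if $q=q'$ and $n\neq n'$.
\end{lem}
\pf List all words in the generators of $Q$ as $x_0,x_1,\dots$. The set $T$ of
triples $(i,j,l)$ with $x_ix_j=x_l$ in $Q$ is recursively enumerable, and these
relations present $Q$. Take a machine for $T$ as in Theorem
\ref{thm:known}(4), with $k-1$ registers. We use the $k$-th coordinate of
$n\in\N^k$ as a bound on the running time, and write $\epsilon_t$ for the
standard basis vectors.

Take generators $z(n),u_1(n),u_2(n),u_3(n)$, $n\in\N^k$, and relations
$$z(n+\epsilon_s)=z(n+\epsilon_t),\qquad
u_t(n+\epsilon_s)=u_t(n)\ \ (s\neq t),\qquad
u_t(m\epsilon_t)=z(m\epsilon_t).$$
They present the free group on $x_m=z(m\epsilon_1)$, $m\in\N$, and
$u_t(n)=x_{n_t}$. For each state $\alpha$ of the machine, add generators
$a_\alpha(n)$ with the following relations. If $\alpha$ is halting,
$a_\alpha(n)=u_1(n)u_2(n)u_3(n)^{-1}$. Otherwise $a_\alpha(n)=1$ for $n_k=0$, and
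$a_\alpha(n)=a_{\alpha'}(n'-\epsilon_k)$ for $n_k>0$, where $(\alpha',n')$ comes
from $(\alpha,n)$ by one step of the machine. By induction on $n_k$, these
relations merely define the new generators. Finally, impose
$a_{\alpha_0}(i,j,l,0,\dots,0,f)=1$ for all $i,j,l,f$, where $\alpha_0$ is the
initial state. This relation is $x_ix_j=x_l$ if the machine halts within $f$
steps, and is vacuous otherwise. So we have presented $Q$. The relators fall
into finitely many families of the form $\prod_i g_i(n+v_i)^{\pm1}$, where
$v_i\in\N^k$ and $n$ ranges over a box set.

Start with the $2$-skeleton of the cubical complex $[0,\infty)^k$, which is
simply connected. Attach a loop at $n$ for each generator $g(n)$. Attach a disc
for each relator, joining consecutive loops by grid paths whose shapes depend
only on the family. The result has fundamental group $Q$, and each edge lies on
a $2$-cell. Let $K$ be its second barycentric subdivision. Colour each vertex
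according to the dimension of the cell of the first subdivision whose
barycentre it is. The vertices and triangles fall into finitely many families
of translates. The vertex of colour $c$ of the triangle $(q,n)$ has the form
$(\tau_c(q),n+v_c(q))$, where $\tau_c(q)$ names a family of vertices. This gives
(1)--(3). \eop

Let $\mathcal{K}$ be the nerve of the covering of $K$ by its triangles. The
nonempty intersections are simplices, so $\pi_1(\mathcal{K})\cong Q$. Choosing a
maximal tree, we label the oriented edges of $\mathcal{K}$ by elements of $Q$ so
that holonomy along loops induces this isomorphism.

Next we enlarge the triangles. Let $Z=\{1,\dots,\kappa\}\times\Z^{6k}$, with
points $(q,x)$, where $x=(x_{t,r})$, $1\leq t\leq k$, $1\leq r\leq6$. The
coordinate $x_{t,r}$ is given the colour $\lceil r/2\rceil$. Define
$$\nu:\Z^{6k}\to\Z^k,\qquad \nu(x)_t=\sum_r x_{t,r},\qquad \Lambda=\ker\nu.$$
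The group $\Lambda$ is generated by the \emph{roots}
$\epsilon_{t,r}-\epsilon_{t,r'}$ and acts on $Z$ by translations. The
\emph{plane} of a triangle $\sigma=(q,n)$ is the $\Lambda$-orbit
$\{(q,x)\mid\nu(x)=n\}$. Let $Z_0$ be the union of these planes. For a nonempty
set $c$ of colours, the \emph{$c$-face} of $\sigma$ is the set of points of its
plane with $x\geq0$ and $x$ supported on the coordinates with colours in $c$.

Suppose that $q<q'$ and that $(q,n)$ and $(q',n+u)$ have common vertices, with
set of colours $c$. Choose $v\in\Z^{6k}$ with $\nu(v)=u$, supported on the
colours $c$, and with at most one nonzero coordinate for each $t$. Let $D$ be
the set of $(q,x)$ such that $x$ is supported on the colours $c$ and
$$x\geq0,\qquad x+v\geq0,\qquad \nu(x)\in E_q,\qquad \nu(x)+u\in E_{q'}.$$
This is a box set, because the sets $\{x\geq0,\ \nu(x)_t\leq m\}$ are. Let $s$ be
the involution of $Z$ which exchanges $(q,x)\in D$ with $(q',x+v)$ and fixes all
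other points. We call $s$ a \emph{gluing}, and write $D_s=D$. We choose one
gluing for each of the finitely many triples $(q,q',u)$, and let $d\geq1$ bound
the absolute values of the entries of all the vectors $v$.

For each pair of triangles joined by $s$, the part of $D_s$ in the plane of the
first is a nonempty product of lattice simplices. Any two of its points are
joined within it by root steps, at most as many as their $\ell^1$-distance.
Each point of the $c$-face is within distance $2kd$ of it. The same is true for
$sD_s$ and the second triangle.

Let $\Gamma$ be the free product of $\Lambda$ and one group of order two for
each gluing. It is finitely presented, and it acts on $Z$ by piecewise
translations. We lift the action to $Z\times Q$ as follows. When a gluing moves
a point from one plane to another, it multiplies the $Q$-coordinate on the left
by the label of the corresponding edge of $\mathcal{K}$. In all other cases the
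generators leave this coordinate unchanged. Put
$$\Fix(\gamma)=\{z\in Z\mid\gamma(z,1)=(z,1)\}.$$
For $z\in Z_0$ and $g\in Q$ there is $\gamma$ with $\gamma(z,1)=(z,g)$. Over the
complement of $Z_0$, the $Q$-coordinate never changes.

\begin{lem}\label{lem:geom}
$(1)$ For each $\gamma\in\Gamma$, all but finitely many $z$ with $\gamma z=z$ lie
in $\Fix(\gamma)$. In particular, $\Fix(\gamma)$ is a box set.\\
$(2)$ Let $\Delta$ be a sufficiently large ball in $\Gamma$. For a box set
$e\subset Z$, put
$$\Gamma_e=\langle\,\delta w\delta^{-1}\mid \delta\in\Gamma,\ w\in\Delta,\
e\subset\delta\,\Fix(w)\,\rangle.$$
Then each $\Fix(\gamma)$ is a finite union of box sets $e$ with
$\gamma\in\Gamma_e$.
\end{lem}
\pf We regard words in the roots and gluings as paths in $Z$. A path in $Z_0$
projects to an edge path in $\mathcal{K}$. Call a loop \emph{short} if it has
trivial holonomy and its length is at most the radius of $\Delta$. A \emph{move}
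is the insertion or deletion of a short loop. We make two observations, valid
when the radius is large.

(a) Two paths with the same end points and the same projection are related by
moves, whose number is bounded in terms of the lengths of the paths. Indeed, we
delete the gluings which fix the current point. We then slide each crossing of
the first path to the corresponding crossing of the second, using the loops
$s^{-1}a^{-1}sa$, $a$ a root, based in $D_s\cap(D_s-a)$. What remains is a
matter of relations in $\Lambda$. In the same way, a backtrack in the
projection can be removed.

(b) Suppose that three triangles share vertices with set of colours
$c\neq\emptyset$, and that $y$ is in the $c$-face of the first. Then some short
loop at $y$ projects to the boundary of the corresponding $2$-simplex of
$\mathcal{K}$. Indeed, each of the three $c$-faces has a point within distance
$kd$ of $y$ in $\Z^{6k}$, and each required crossing can be made within
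distance $2kd$ of such a point.

By (a) and (b), every loop with trivial holonomy can be contracted by moves.

Now fix a word $\gamma$ of length $\ell$ and let $\gamma z=z$, where $z=(q,x)$.
If this loop makes no crossing, it is contracted by a number of moves bounded
in terms of $\ell$. Otherwise, let $c$ be the intersection of the colour sets
of its crossings. Each step changes the coordinates by at most $d$. Hence all
coordinates of $x$ are at least $-d\ell$, and those with colours outside $c$
have absolute value at most $d\ell$. So $c$ is empty for only finitely many
$z$.

Suppose $c\neq\emptyset$. Since $\nu(x)\geq0$, the point $z$ is at a distance
bounded in terms of $\ell$ from a point $y$ in the $c$-face of its triangle
$\sigma_0$. All triangles $\sigma_j$ visited by the loop contain the vertices
of $\sigma_0$ with colours in $c$. Up to backtracks, the projection of the loop
is the product of the loops $(\sigma_0,\sigma_j,\sigma_{j+1},\sigma_0)$. By (b),
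the nondegenerate ones lift to short loops at $y$. So the holonomy is trivial,
which proves (1). By (a), the number of moves needed is again bounded in terms
of $\ell$.

A contraction of the loop at $z$ expresses $\gamma$ as a product of elements
$\delta w\delta^{-1}$ with $w\in\Delta$ and $z\in\delta\,\Fix(w)$. By the bounds
above, finitely many expressions serve for all $z\in\Fix(\gamma)$. For each
expression, let $e$ be the intersection of the box sets $\delta\,\Fix(w)$ which
occur in it. This proves (2). \eop

We fix such a $\Delta$, of radius at least $4$. Let $W=\Gamma^{(J)}\rtimes H$.
We write $\gamma_j$ for the copy of $\gamma$ at $j\in J$, and
$\gamma_I=\prod_{j\in I}\gamma_j$ for finite $I\subset J$. The group $W$ acts on
$J\times Z\times Q$. For $a\in A$ and a box set $e\subset Z$, let $a^e$ be the
permutation which sends $(j,z,g)$ to $(aj,z,g)$ if $z\in e$, and fixes it
otherwise.

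Call two half-spaces of $Z$ \emph{near} if they involve different coordinates,
or if their boundaries are parallel and at distance at most one. Let $U'$ be
generated by $W$ and symbols $y(p,b)$, where $p$ is a half-space and $b\in A$ is
a $3$-cycle, subject to the following relations.

\begin{itemize}
\item[(R1)] $hy(p,b)h^{-1}=y(p,hbh^{-1})$ for $h\in H$; $[\gamma_j,y(p,b)]=1$ for
$j\notin\supp b$; and
$\lambda_{\supp b}\,y(p,b)\,\lambda_{\supp b}^{-1}=y(p+\lambda,b)$ for
$\lambda\in\Lambda$.
\item[(R2)] $[y(p,b),y(p',b')]=1$ if $b$ and $b'$ have disjoint supports.
\item[(R3)] $y(p,b)y(p^c,b)=b$. If $p,q$ are near and $|I|=6$, the symbols $y(r,b)$
with $r\in\{p,p^c,q,q^c\}$ and $b\in\Alt(I)$ satisfy all relations of the finite
group generated by the permutations $b^r$.
\end{itemize}

The group $U'$ is finitely presented. Indeed, $W$ is, by Theorem
\ref{thm:known}. There are finitely many $\Lambda$-orbits of half-spaces. So
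(R1) amounts to adjoining finitely many generators $y(p,b)$, each commuting with
a subgroup of $W$. This subgroup is generated by the centralizer of $b$ in $H$,
the $\gamma_j$ with $j\notin\supp b$, and the $\lambda_{\supp b}$ with
$p+\lambda=p$, and hence is finitely generated. The relations (R2) are finite in
number up to conjugacy, because $p$ and $p'$ can be translated independently. So
are the relations (R3), because any two coordinates of an element of $\Lambda$
can be prescribed.

The action of $W$ extends to an action $\pi$ of $U'$, with $\pi(y(p,b))=b^p$. Let
$L$ be the subgroup generated by all $y(p,b)$. It contains $A$. For finite
$I\subset J$, let $L_I$ be generated by the $y(p,b)$ with $b\in\Alt(I)$, and let
$U_I$ be generated by $L_I$ and the $\gamma_j$, $j\in I$. Then $U_I$ and $U_{I'}$
commute when $I\cap I'=\emptyset$. Since $[a^e,b^f]=[a,b]^{e\cap f}$, the group
$\pi(L_I)$ contains $\Alt(I)^e$ for every box set $e$ when $|I|\geq5$.

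\begin{lem}\label{lem:bool}
The kernel of $\pi|_L$ is central in $L$.
\end{lem}
\pf A map defined on the $3$-cycles of $A$ extends to a homomorphism on $A$ if it
does so on each $\Alt(I)$ with $|I|=6$. This follows from Carmichael's
presentation $t_i^3=(t_it_j)^2=1$, $i\neq j$, for the generators
$t_i=(1\,2\,i)$. In particular, $b\mapsto y(p,b)$ extends to a homomorphism
$\rho_p:A\to L$. Call $p$ and $q$ \emph{compatible} if $\pi$ is injective on the
group generated by $A$, $\rho_p(A)$ and $\rho_q(A)$. This is unaffected by
passing to complements. In this case let $\rho_{p,q}(a)$ be the lift of
$a^{p\cap q}$ to that group. For a $3$-cycle $b$, we have $\rho_{p,q}(b)\in L_I$
for every $5$-element set $I\supset\supp b$.

\emph{Step 1: near half-spaces are compatible.} Let $e$ be an atom of the Boolean
algebra generated by $p$ and $q$, and $b$ a $3$-cycle. By (R3), each $6$-element
set $I\supset\supp b$ determines a lift of $b^e$. Two such sets with five common
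elements determine the same lift, since it can be written with generators
supported on those five. Hence the lift is independent of $I$. These lifts extend
to homomorphisms on $A$, which commute for distinct atoms. Together they give a
section of $\pi$ whose image is the group in question.

\emph{Step 2: if $p$ is compatible with $q$ and with $r$, then $\rho_{p,q}(A)$
commutes with $\rho_{p^c,r}(A)$.} Fix a $3$-cycle $b$. The group $A$ is generated
by the $3$-cycles $a=(j\,i\,l)$ with $j,l\notin\supp b$. With two unused indices
$u,v$ we have $a=[(j\,i\,u),(j\,l\,v)]$, and so
$$\rho_{p,q}(a)=[\rho_p((j\,i\,u)),\ \rho_q((j\,l\,v))].$$
The element $\rho_{p^c,r}(b)$ commutes with the first entry because $p$ and $r$
are compatible. It commutes with the second by (R2), because it lies in some
$L_I$ with $j,l,v\notin I$.

\emph{Step 3: all pairs are compatible.} We use induction on the distance between
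parallel boundaries. Let $p\subsetneq q\subsetneq r$, with $q$ compatible with $p$
and with $r$. By Step 2, the images of $\rho_p=\rho_{q,p}$ and
$\rho_{r^c}=\rho_{q^c,r^c}$ commute. Together with $A$, they generate a quotient
of $(A\times A)\rtimes A\cong A^3$. This group acts faithfully through $\pi$,
because $p$, $r\setminus p$ and $r^c$ are nonempty.

\emph{Step 4.} Let $P$ be a finite set of half-spaces, closed under complements,
and let $L_P$ be the perfect group generated by the $\rho_p(A)$, $p\in P$. Let
$N_p$ be generated by the $\rho_{p,q}(A)$, $q\in P$. By Step 2,
$[N_p,N_{p^c}]=1$. Also $L_P=N_pN_{p^c}$, since
$\rho_q(a)=\rho_{p,q}(a)\rho_{p^c,q}(a)$. So $N_p$ is normal in $L_P$. It is the
normal closure of $\rho_p(A)$, since $\rho_{p,q}(A)=[\rho_p(A),\rho_q(A)]$. If
$p\cap q=\emptyset$, it follows that $N_q\subset N_{p^c}$, and so $[N_p,N_q]=1$.

Order the complementary pairs in $P$. Since $L_P$ is perfect, it is the product
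of the normal subgroups $M=[\cdots[N_{p_1},N_{p_2}],\dots,N_{p_m}]$, where $p_i$
runs over the $i$-th pair. If two of the $p_i$ are disjoint, then $M=1$. Otherwise
the $p_i$ have a common point $z$, as they are coordinate half-spaces. Then
$\rho_p(a)$ acts trivially on $M$ if $z\notin p$, and therefore acts as $a$ if
$z\in p$. So every $g\in L_P$ acts on $M$ as the element of $A$ by which $\pi(g)$
acts over $z$. Hence $L_P\cap\ker\pi$ is central in $L_P$. The group $L$ is the
directed union of the $L_P$. \eop

For a box set $e$ and a finite set $I$ with $|I|\geq5$, let $M(e,I)$ be the
perfect subgroup of $L$ with image $\Alt(I)^e$. It is finite, being a perfect
central extension of a finite group. Lemma \ref{lem:perf}(1) gives the following
principle, which we use repeatedly.

\medskip
$(*)$ \emph{A subgroup of $L$ whose image contains $\Alt(I)^e$ contains $M(e,I)$.}
\medskip

In particular $M(e,I)\subset L_I$, and $M(e,I)$ is generated by the $M(e,I')$ with
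$I'\subset I$ and $|I'|=5$. Fix $i_0\in I_0\subset J$ with $|I_0|=5$. We define
$U$ by adding the following relations to $U'$.

\begin{itemize}
\item[(R4)] For $w\in\Delta$, the element $w_{i_0}$ centralizes $M(\Fix(w),I_0)$.
\item[(R5)] Let $s$ be a gluing. Let $e$ be one of the sets $D_s\cap(D_s-a)$, $a$
a root, or $D_s\cap\{x_{t,r}\geq m\}$, $0\leq m\leq d$. For each $g\in M(e,I_0)$,
the element $s_{I_0}gs_{I_0}^{-1}$ equals a chosen element of $L$ with the same
image under $\pi$.
\end{itemize}

There are finitely many new relations, and $\pi$ respects them. So $U$ is finitely
presented. From now on all subgroups are taken in $U$. Lemma \ref{lem:bool} and
$(*)$ remain true. Conjugating by $H$, we see that (R4) and (R5) hold for every
choice of $i_0\in I_0$.

\begin{lem}\label{lem:equiv}
$(1)$ $\gamma_IM(e,I)\gamma_I^{-1}=M(\gamma e,I)$ for all $\gamma\in\Gamma$.\\
$(2)$ If $e\subset\Fix(\gamma)$, then $\gamma_i$ centralizes $M(e,I)$ for every
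$i\in I$.
\end{lem}
\pf We first prove (2) for $\gamma=w\in\Delta$. We may enlarge $I$, so assume
$|I|\geq6$. The element $w_i$ centralizes $M(\Fix(w),I)$ by (R4), and it
centralizes $M(e,I\setminus\{i\})$ by (R1). By $(*)$, the group generated by these
two contains $M(e,I)$.

It is enough to prove (1) for $|I|=5$ and for generators of $\Gamma$. By the
uniqueness in Lemma \ref{lem:perf}(1), we need only show that
$\gamma_IM(e,I)\gamma_I^{-1}\subset L$. For $\gamma\in\Lambda$ this follows from
(R1). Let $\gamma=s$ be a gluing, put $D=D_s$, and call $e$ \emph{good} if the
inclusion holds. By $(*)$, good sets are closed under unions, intersections and
differences.

Let $a$ be a root, and let $e\subset D\cap(D-a)$ be good. We have $sa=asw$, where
$w=s^{-1}a^{-1}sa\in\Delta$ and $e\subset\Fix(w)$. By the first paragraph,
conjugation by $s_I$ carries $M(e+a,I)$ to $M(se+a,I)$. So $e+a$ is good.

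Fix $(t,r)$ and put $D_m=D\cap\{x_{t,r}\geq m\}$. By (R5), $D_m$ is good for
$m\leq d$. If the colour of $x_{t,r}$ is not a colour of $s$, then $D_m$ is empty
for $m>0$. Otherwise let $a=\epsilon_{t,r}-\epsilon_{t,r'}$, where $r'\neq r$ has
the same colour as $r$. Then
$$D_{m+1}=\bigl(D_m\cap(D-a)\bigr)+a\qquad(m\geq d).$$
So all $D_m$ are good, and hence all box sets in $D$ are good. Since $s^2=1$, so are
those in $sD$. The box sets disjoint from $D\cup sD$ lie in $\Fix(s)$, and are good
by the first paragraph. This proves (1).

If $w\in\Delta$ and $e\subset\delta\,\Fix(w)$, then
$(\delta w\delta^{-1})_i=\delta_Iw_i\delta_I^{-1}$ centralizes
$\delta_IM(\delta^{-1}e,I)\delta_I^{-1}=M(e,I)$. So (2) holds when
$\gamma\in\Gamma_e$. The general case follows from Lemma \ref{lem:geom}(2) and
$(*)$. \eop

Let $N$ be the normal closure of $L$ in $U$. It lies in the normal subgroup
$\bigcup_IU_I$.

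\begin{lem}\label{lem:central}
The group $C=N\cap\ker\pi$ is central in $N$.
\end{lem}
\pf Since $C$ is normal in $U$, it is enough to show that each $g\in C$ centralizes
$L_I$ for every finite $I$ with $g\in U_I$ and $|I|\geq5$. Choose
$F\subset J\setminus I$ with $|F|=4$. For $i\in I$ and $\gamma\in\Gamma$, put
$$M(e,i,\gamma)=\gamma_iM(e,F\cup\{i\})\gamma_i^{-1}
=\gamma_IM(e,F\cup\{i\})\gamma_I^{-1}.$$
We compute the conjugates of this group by the generators of $U_I$. For
$\delta_j$, the conjugate is $M(e,i,\delta\gamma)$ if $j=i$, and is
$M(e,i,\gamma)$ if $j\neq i$. Next let $y=y(p,b)\in M(p,I)$. By Lemma
\ref{lem:equiv}(1), $\gamma_I^{-1}y\gamma_I$ is an element of $L$ with image
$b^{\gamma^{-1}p}$. So the conjugate by $y$ is $M(e,b(i),\gamma)$ if
$e\subset\gamma^{-1}p$, and is $M(e,i,\gamma)$ if $e\subset\gamma^{-1}p^c$.

Fix $i\in I$. By induction on the length of $g$, there is a finite partition of $Z$
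into box sets with the following property. For each nonempty box set $e$ contained
in one part, there are $i'\in I$ and $\gamma\in\Gamma$ with
$$gM(e,i,1)g^{-1}=M(e,i',\gamma).$$
As $\pi(g)=1$, the groups $M(e,i,1)$ and $M(e,i',\gamma)$ have the same orbits.
Consider the orbit of $(f,z,1)$, where $f\in F$ and $z\in e$. Its only point with
first coordinate outside $F$ is $(i,z,1)$ for the first group, and
$(i',\gamma(z,1))$ for the second. Hence $i'=i$ and $e\subset\Fix(\gamma)$. By Lemma
\ref{lem:equiv}(2), $g$ normalizes $M(e,i,1)$. Its commutators with this group lie
in $L\cap\ker\pi$. So $g$ centralizes it, by Lemmas \ref{lem:bool} and
\ref{lem:perf}(2).

By $(*)$, $g$ centralizes $M(p,F\cup\{i\})$ for every half-space $p$ and every
$i\in I$. The groups $\Alt(F\cup\{i\})$ generate $\Alt(F\cup I)$. Using $(*)$ again,
we see that $g$ centralizes every $M(p,I)$, and hence $L_I$. \eop

\noindent\textbf{Proof of Proposition \ref{prop:main}.}
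The group $U/N$ is a quotient of $W$ in which $A$ is trivial. In it $\gamma_i=\gamma_j$
for all $i,j$, so the image of $\Gamma^{(J)}$ is abelian. Thus $U/N$ is elementary
amenable.

The action $\pi$ commutes with right multiplication by $Q$, and it covers an action
on $J\times Z$. Let $B$ be the kernel of the action of $N$ on $J\times Z$. The group
$U_I$ acts on $I\times Z$ by piecewise translations and fixes the other points. By
Lemma \ref{lem:pt}, $N/B$ is elementary amenable, and therefore so is $U/B$.

An element of $B$ acts by $(j,z,g)\mapsto(j,z,f(j,z)g)$ for some function $f$, which
is trivial outside $J\times Z_0$. The element lies in some $U_I$, so its action is
given piecewise by finitely many elements of $\Gamma$. By Lemma \ref{lem:geom}(1),
$f$ has finite support. Hence $B/C\subset\bigoplus_{J\times Z_0}Q$.

Conversely, fix $z\in Z_0$. The group $\pi(N)$ contains $A^{\{z\}}$. It is normalized
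by the elements $\gamma_j$ with $\gamma z=z$, which realize all left multiplications
on $\{(j,z)\}\times Q$. So $\pi(N)$ contains the normal closure of $A$ in
$Q^{(J)}\rtimes A$, acting on $J\times\{z\}\times Q$. By the computation
(\ref{eq:wr}), it contains the copy of $[Q,Q]=Q$ at each $(j,z)$. Thus
$B/C=\bigoplus_{J\times Z_0}Q$. The action of $U$ on it has the stated form, because
$\pi$ commutes with right multiplication. Finally, $C$ is central in $B$ by Lemma
\ref{lem:central}. \eop

\noindent\textbf{Proof of Theorem \ref{thm:main}.}
Let $Q\in\mathcal{C}$ be the group given by Lemma \ref{lem:mit}. It is perfect.

(1) Here $Q$ is recursively presented. The group $U$ of Proposition \ref{prop:main}
is finitely presented and lies in $\mathcal{C}$. It contains a central extension of
$Q$, and hence contains $G$.

(2) Let $\Pi$ be the free product of countably many copies of $A_5$, and write
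$Q=\Pi/R_0$. For $w\in\Pi$, let $\Pi_w$ be the quotient of $\Pi$ by the relation
$w=1$. Form the free product of $\Pi$ and all the groups $\Pi\times\Pi_w$. For every
$w$, identify each $g\in\Pi$ with $(g,\bar g)\in\Pi\times\Pi_w$. The resulting group
$\widehat Q$ is perfect and recursively presented.

Let $R$ be the normal closure in $\widehat Q$ of the first factors of
$\Pi\times\Pi_w$ for $w\in R_0$, and of the second factors for $w\notin R_0$. It is
generated by perfect groups, so it is perfect. Killing the first factor imposes
exactly the relation $w=1$ on $\Pi$, and killing the second imposes nothing. In both
cases the remaining factor is identified with the image of $\Pi$. Hence
$\widehat Q/R\cong Q$.

Apply Proposition \ref{prop:main} to $\widehat Q$. The subgroup $\bigoplus R$ of
$B/C=\bigoplus\widehat Q$ is perfect and $U$-invariant. By Lemma \ref{lem:perf}(1),
it has a unique perfect lift $\widetilde R\subset B$, which is therefore normal in
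$U$. By Theorem \ref{thm:known}(3), $U/\widetilde R$ is of type $\FP_2$. Its normal
subgroup $B/\widetilde R$ is a central extension of $\bigoplus Q$, and the quotient is
elementary amenable. So $U/\widetilde R$ lies in $\mathcal{C}$, and it contains $G$ by
Lemma \ref{lem:mit}. \eop

We close with three applications. A finitely generated subgroup of a finitely
presented group is recursively presented, so Theorem \ref{thm:main}(1) gives the
following characterization.

\begin{cor}
A finitely generated group embeds in a finitely presented amenable group if and only
if it is amenable and recursively presented. The same is true with ``elementary
amenable'' in place of ``amenable''.
\end{cor}

P.~Hall \cite{Hal} constructed continuum many pairwise nonisomorphic finitely generated
solvable groups. A countable group contains only countably many of them, and there are
only countably many finitely presented groups. Hence Theorem \ref{thm:main}(2) has the
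following consequence.

\begin{cor}
There are continuum many pairwise nonisomorphic elementary amenable groups of type
$\FP_2$. All but countably many of them are not finitely presented, and do not even
embed in a finitely presented group.
\end{cor}

Finally, take the direct sum of the groups $G/G^{(n)}$ over all finite presentations
$G$ and all $n\geq1$. It is recursively presented and elementary amenable, so Theorem
\ref{thm:main}(1) applies to it.

\begin{cor}
There is a finitely presented elementary amenable group which contains every finitely
presented solvable group.
\end{cor}

\end{document}
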